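# The Kato square root problem on arbitrary open sets and on metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kato square root estimate for complex elliptic systems whenever the functions in the form domain satisfy a quantitative differentiability inequality. This covers Dirichlet conditions on every open set, every boundary condition with the Sobolev extension property, every doubling metric space with a Poincaré inequality, and every complete manifold with Ricci curvature bounded below. The method also solves the parabolic and kinetic problems with Dirichlet conditions on arbitrary open sets. For Neumann conditions we show that the square root property fails on some bounded domain in each dimension $d\ge3$.

## 1. Introduction

Let $D:\mathcal V\subset L^2(X;\mathbb C^m)\to L^2(X;\mathbb C^n)$ be closed and densely defined, for instance a gradient with boundary conditions. Let $A$ be a measurable matrix function with
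$$|A|\le a_1,\qquad \operatorname{Re}\langle ADu,Du\rangle\ge a_0\|Du\|^2\quad(u\in\mathcal V),\qquad a_0>0,$$
and put $L=D^*AD$. We say that $D$ has the *Kato property* if $\operatorname{dom}L^{1/2}=\mathcal V$ for every such $A$. The property is *homogeneous* if also $\|L^{1/2}u\|\approx\|Du\|$. The question for boundary value problems goes back to Kato and to J.-L. Lions [Li].

### Previous results

* The case of $\mathbb R^d$ was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [AHLMT]. The analogue for abstract forms is false (McIntosh [Mc]).
* On open sets, following work of Auscher–Tchamitchian, Axelsson–Keith–McIntosh and Egert–Haller-Dintelmann–Tolksdorf, the best result is that of Bechtel, Egert and Haller-Dintelmann [BEH]; see also [BHSTW]. It requires an Ahlfors–David regular Dirichlet part and local uniformity near the Neumann part. I know of no earlier counterexample on a Euclidean domain.
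* The Dirichlet case on arbitrary domains, with potentials, was announced in the preprint [BO]. To my knowledge it was withdrawn, and [BHSTW] treats [BEH] as the state of the art. Nothing from [BO] is used here.
* Other known settings include $A_2$ weights [CR], Lie groups [BEM], manifolds with Ricci and injectivity radius bounds [BM], and rough perturbations of such metrics [Ba].
* The parabolic problem was solved on the whole space by Auscher, Egert and Nyström [AEN]. On cylinders, Ouhabaz [O] needs time regularity of $A$, and the measurable case is left open in [BHSTW]. Nyström [N] recently solved the kinetic problem on the whole space.

### Results

**Theorem A.** *Let $\Omega\subset\mathbb R^d$ be any open set.*

1. *Let $0\le V\in L^1_{\rm loc}(\Omega)$ and $\mathcal V=\{u\in H^1_0(\Omega)^m:V^{1/2}u\in L^2\}$. Then $Du=(\nabla u,V^{1/2}u)$ has the homogeneous Kato property, with constants depending only on $d,m,a_0,a_1$.*
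2. *Let $H_0^1(\Omega)^m\subset\mathcal V\subset H^1(\Omega)^m$ be a closed subspace, invariant under multiplication by compactly supported Lipschitz functions. Suppose each $u\in\mathcal V$ has an extension $U$ to $\mathbb R^d$ with $\|U\|_{H^1}\le C\|u\|_{H^1}$, and also $\|U\|_2\le C\|u\|_2$ if $d\le2$. Then $Du=(u,\nabla u)$ has the homogeneous Kato property.*

A *PI space* is a complete metric space with a doubling measure and a weak $(1,2)$-Poincaré inequality. It carries Cheeger's gradient $\nabla$ [Ch].

**Theorem B.** *Let $X$ be a PI space, or a complete connected Riemannian manifold with Ricci curvature bounded below. For every open $\Omega\subset X$, including $X$ itself, $\nabla$ on $H^1_0(\Omega)^m$ has the Kato property. It is homogeneous if $X$ is an unbounded PI space.*

For the next theorem let $0\le k\le d$, $(x,y,t)\in\mathbb R^d\times\mathbb R^k\times\mathbb R$, $x'=(x_1,\dots,x_k)$ and $T=\partial_t-x'\cdot\nabla_y$. The case $k=0$ is parabolic and $k=d$ is kinetic.

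**Theorem C.** *Let $\Omega\subset\mathbb R^d$ be any open set and $\mathcal O=\Omega\times\mathbb R^{k+1}$. Let $A:\mathcal O\to\mathbb C^{d\times d}$ be measurable, with $|A|\le a_1$ and $\operatorname{Re}A\ge a_0>0$. Define $H=T-\operatorname{div}_xA\nabla_x$ by its form on*
$$\mathbb V=L^2(\mathbb R^{k+1};H^1_0(\Omega))\cap\operatorname{dom}|T|^{1/2}.$$
*Then $H$ is maximal accretive, $\operatorname{dom}H^{1/2}=\mathbb V$, and*
$$\|H^{1/2}u\|\approx\|\nabla_xu\|+\||T|^{1/2}u\|.$$
*The same holds for $H^*$. The constants depend only on $d,a_0,a_1$.*

The main theorem of [N] is the case $k=d$, $\Omega=\mathbb R^d$.

**Theorem D.** *Let $d\ge3$ and $0<\varepsilon\le\frac12$. There are a bounded connected open set $\Omega\subset\mathbb R^d$ and a measurable $a:\Omega\to\mathbb C$ with $|a-1|\le\varepsilon$ such that the Neumann operator $L=-\operatorname{div}a\nabla$ satisfies $H^1(\Omega)\not\subset\operatorname{dom}L^{1/2}$.*

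The Neumann problem on arbitrary planar domains is not settled here.

### Method and conventions

The usual proofs compare $Du$ with its averages, and this is where regularity of the geometry enters. We compare $Du$ with finite-dimensional spaces of harmonic gradients, which may be arbitrarily degenerate. Lemma 2.1 is a local $T(b)$ theorem that is insensitive to such degeneracy. Its proof adapts the "Bellman function with a parameter" that Culiuc and Treil [CT], following a suggestion of Nazarov, used for the matrix-weighted Carleson embedding. No earlier case of the Kato conjecture is used.

We write $\|\cdot\|_S$ for the $L^2(S)$ norm. A closed subspace and its orthogonal projection are denoted by the same letter. For a maximal accretive $L$ put $\mathcal R_\lambda=(1+\lambda^2L)^{-1}$. We use the standard equivalence, with absolute constants (see [N, Lemma 4.1]),
$$\mathcal S_L(u)^2:=\int_0^\infty\|u-\mathcal R_\lambda u\|^2\frac{d\lambda}{\lambda^3}\approx\|L^{1/2}u\|^2\qquad(u\in\operatorname{dom}L^{1/2}).\tag{1.1}$$

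## 2. An embedding lemma

A *forest* is a finite partially ordered set in which the elements above any given element form a chain. We write $\operatorname{ch}Q$ for the set of children of $Q$.

Let $\mathcal K$ be a Hilbert space. For each $Q$ in a forest let $\mathcal W_Q\subset\mathcal K_Q$ be closed subspaces, both increasing in $Q$, with $\mathcal K_Q\perp\mathcal K_R$ when $Q$ and $R$ are incomparable. Put $E_Q=\mathcal K_Q\ominus\mathcal W_Q$. Let $Y_Q\subset E_Q$ be a subspace of dimension at most $N$, with projection $\pi_Q$, and let $\gamma_Q$ be a nonnegative quadratic form on $Y_Q$. Set
$$\rho_Q(F)=\|(E_Q-\pi_Q)F\|^2.$$

**Lemma 2.1.** *Suppose that for each $Q$ and $v\in Y_Q$ there is $b\in\mathcal K$ with*
$$\pi_Qb=v,\qquad\|b-v\|^2+\sum_{R\le Q}\big(\rho_R(b)+\gamma_R(\pi_Rb)\big)\le\Lambda\|v\|^2.\tag{2.1}$$
*Then for all $F\in\mathcal K$ and $\tau\ge2$,*
$$\sum_Q\gamma_Q(\pi_QF)\le\frac{20N}{\tau}(1+N^2\tau\Lambda)^{2N}\Big(\|F\|^2+\sum_Q\rho_Q(F)\Big).\tag{2.2}$$

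*Proof.* The spaces $Z_Q=\mathcal W_Q\ominus\bigoplus_{R\in\operatorname{ch}Q}\mathcal W_R$ are mutually orthogonal. Put $\omega_Q(F)=\rho_Q(F)+\|Z_QF\|^2$. Since $\bigoplus_{R\in\operatorname{ch}Q}E_R\subset E_Q\oplus Z_Q$,
$$\sum_{R\in\operatorname{ch}Q}\|\pi_RF\|^2\le\|\pi_QF\|^2+\omega_Q(F).\tag{2.3}$$

Let $G_Q(b)=\sum_{R\le Q}(\omega_R(b)+\gamma_R(\pi_Rb))$. A quotient of a Hilbertian seminorm is Hilbertian, so there is an operator $M_Q\ge0$ on $Y_Q$ with
$$\langle M_Qv,v\rangle=\inf\{G_Q(b):\pi_Qb=v\}.$$
As $\sum_{R\le Q}\|Z_Rb\|^2=\|\mathcal W_Q(b-v)\|^2$, hypothesis (2.1) gives $M_Q\le\Lambda$.

Fix $F$ and define
$$\Phi_Q=\inf_b\big(\|\pi_Q(F-b)\|^2+\tau G_Q(b)\big)=\min_{v\in Y_Q}\big(\|\pi_QF-v\|^2+\tau\langle M_Qv,v\rangle\big).$$
The minimum is attained at $v_Q(\tau)=(1+\tau M_Q)^{-1}\pi_QF$. Take any $b$ with $\pi_Qb=v_Q(\tau)$ and use it as a competitor for each child. By (2.3),
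$$\sum_{R\in\operatorname{ch}Q}\Phi_R\le\|\pi_Q(F-b)\|^2+\omega_Q(F-b)+\tau\big(G_Q(b)-\omega_Q(b)-\gamma_Q(v_Q(\tau))\big).$$
Since $\tau\ge2$, we have $\omega_Q(F-b)-\tau\omega_Q(b)\le2\omega_Q(F)$. Taking the infimum over these $b$ gives
$$\tau\gamma_Q(v_Q(\tau))\le\Phi_Q-\sum_{R\in\operatorname{ch}Q}\Phi_R+2\omega_Q(F).$$
Sum over $Q$ and use $\Phi_Q\le\|\pi_QF\|^2$ at the roots:
$$\sum_Q\gamma_Q(v_Q(\tau))\le\frac3\tau\Big(\|F\|^2+\sum_Q\rho_Q(F)\Big)\qquad(\tau\ge2).\tag{2.4}$$

We want an estimate at $\tau=0$. By Cramer's rule, $\det(1+\tau M_Q)\,v_Q(\tau)$ is a polynomial in $\tau$ of degree less than $N$. Lagrange interpolation at $\tau,4\tau,\dots,N^2\tau$ gives
$$\pi_QF=\sum_{j=1}^Nc_j\det(1+j^2\tau M_Q)\,v_Q(j^2\tau),$$
where
$$|c_j|=\prod_{i\ne j}\frac{i^2}{|i^2-j^2|}=\frac{2(N!)^2}{(N-j)!\,(N+j)!}\le2.$$
Hence $\gamma_Q(\pi_QF)\le4N(1+N^2\tau\Lambda)^{2N}\sum_j\gamma_Q(v_Q(j^2\tau))$. Now apply (2.4) and $12\sum j^{-2}<20$. ∎

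## 3. Localisation

Let $X$ be a separable metric space with a $\sigma$-finite Borel measure, and let $0<r_0\le\infty$. We assume the following.

* **(H0)** Every ball of radius $r<r_0$ is covered by $C_0$ balls of radius $r/2$.
* **(H1)** If $\chi$ is real and Lipschitz with bounded support and $u\in\mathcal V$, then $\chi u\in\mathcal V$ and $|D(\chi u)-\chi Du|\le C_0\operatorname{Lip}(\chi)1_{\operatorname{supp}\chi}|u|$.
* **(H2)** If $u\in\mathcal V$ vanishes outside a ball of radius $r<r_0$, then $\|u\|\le C_0r\|Du\|$.

Balls are open. We only use balls so small that the fixed dilates which occur have radius less than $r_0$.

By (H1), $Du=0$ on any ball on which $u=0$. Applying (H1) twice and using Young's inequality gives the Caccioppoli inequality
$$\operatorname{Re}\langle ADh,D(\chi^2h)\rangle\ge\tfrac{a_0}2\|D(\chi h)\|^2-C\operatorname{Lip}(\chi)^2\|h\|_{\operatorname{supp}\chi}^2.\tag{3.1}$$

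For an open set $S$ let $W_S=\{w\in\mathcal V:w=0\text{ and }Dw=0\text{ a.e. outside }S\}$. We say that $Lh=f$ in $S$ if $\langle ADh,Dw\rangle=\langle f,w\rangle$ for all $w\in W_S$. We call $h$ *harmonic* in $S$ if $Dh\perp DW_S$.

Let $\mathcal B$ consist of the balls $B(x,2^j)$, where $2^j<cr_0$ and $x$ runs through a maximal $2^j$-separated set. For a ball $B$ of radius $r$ define the quadratic form
$$\alpha_B(u)=\inf\big\{r^{-2}\|u-h\|_{2B}^2+r^2\|f\|_{2B}^2:\ h\in\mathcal V,\ Lh=f\text{ in }2B\big\}.$$

**Lemma 3.1.** $\mathcal S_L(u)^2\lesssim\sum_{B\in\mathcal B}\alpha_B(u)+r_0^{-2}\|u\|^2$.

*Proof.* Let $\epsilon r/2<\lambda\le\epsilon r$ and $z=u-\mathcal R_\lambda u$. If $Lh=f$ in $2B$, then $g=\mathcal R_\lambda u-h$ solves $g+\lambda^2Lg=u-h-\lambda^2f$ there. Test with $\chi^2g$, where $\chi$ is a cutoff between $B$ and $2B$. By (3.1),
$$\|g\|_B\lesssim\|u-h-\lambda^2f\|_{2B}+\epsilon\|g\|_{2B}.$$
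Since $g=(u-h)-z$, this yields $\|z\|_B^2\le Cr^2\alpha_B(u)+C\epsilon^2\|z\|_{2B}^2$.

Sum over the balls of radius $r$ in $\mathcal B$. They cover $X$ and their doubles have bounded overlap, so the last term is absorbed for a small fixed $\epsilon$. Now integrate in $\lambda$ and sum over $r$. For $\lambda\gtrsim r_0$ use $\|z\|\le2\|u\|$. ∎

Call a finite family of balls *$K$-separated* if any two members either have the same radius $r$ and centres at least $Kr$ apart, or have radii differing by a factor of at least $K$. By (H0) and greedy colouring, every finite subset of $\mathcal B$ splits into boundedly many $K$-separated families. It therefore suffices to bound $\sum\alpha_B(u)$ over one such family.

**Cores.** We use a familiar construction (compare [LS]). Fix $\kappa\ge6$ and a $10\kappa$-separated family. To each ball $B$ we assign an *inner core* $Q$ and an *outer core* $Q^+$, in order of increasing radius:

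* $Q$ is the union of $3B$ with those outer cores of strictly smaller balls that meet $3B$;
* $Q^+$ is defined in the same way from $\kappa B$.

By induction,
$$3B\subset Q\subset4B,\qquad\kappa B\subset Q^+\subset(\kappa+1)B.$$
Moreover, the outer core of a smaller ball is either contained in $Q$ or disjoint from it, and likewise for $Q^+$. Indeed, by induction the smaller outer cores are pairwise nested or disjoint, and we have adjoined exactly the maximal ones that meet the ball.

So the cores form a forest in which incomparable members are disjoint. We order them by inclusion, breaking ties by radius and putting $Q<Q^+$. The letters $Q,R$ always denote inner cores, and Lemma 2.1 will be applied to the forest of inner cores. Note that $R<Q$ implies $R^+\subset Q$. We write $B_S$ and $r_S$ for the ball and radius belonging to a core $S$.

By (H2), $W_S$ is a Hilbert space with norm $\|Dw\|$. Let $P_Su\in W_S$ be the element for which $u-P_Su$ is harmonic in $S$. In the forest of all cores put $\Delta_S=P_S-\sum_{S'\in\operatorname{ch}S}P_{S'}$.

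**Lemma 3.2.** *For every core $S_0$,*
$$\sum_{S\le S_0}\big(\|D\Delta_Su\|^2+r_S^{-2}\|P_Su\|^2\big)\lesssim\|Du\|_{S_0}^2.$$

*Proof.* The fields $D\Delta_Su$ are orthogonal and sum to $DP_{S_0}u$. This bounds the first sum. Next, $P_Su=\sum_{S'\le S}\Delta_{S'}u$, and the cores containing a given point have geometrically decreasing radii. Pointwise Cauchy–Schwarz and (H2) give
$$r_S^{-2}\|P_Su\|^2\lesssim\sum_{S'\le S}\frac{r_{S'}}{r_S}\|D\Delta_{S'}u\|^2.$$
Sum over $S$. ∎

## 4. The elliptic theorem

The last hypothesis is quantitative differentiability.

* **(H3)** There are $K$ and $N$ such that, for every $K$-separated family, there are subspaces $\mathcal P_B\subset L^2(6B)$ of dimension at most $N$ with
$$\sum_Br_B^{-2}\operatorname{dist}_{L^2(6B)}(u,\mathcal P_B)^2\le C_0\|Du\|^2\qquad(u\in\mathcal V).$$

The elements of $\mathcal P_B$ need not satisfy any boundary condition, so (H3) passes to subspaces of $\mathcal V$.

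**Theorem 4.1.** *Under (H0)–(H3), $D$ has the Kato property, and*
$$\|L^{1/2}u\|+r_0^{-1}\|u\|\approx\|Du\|+r_0^{-1}\|u\|.$$
*The constants depend only on $C_0,K,N,a_0,a_1$.*

*Proof.* Fix a $\max(K,60)$-separated subfamily of $\mathcal B$ and form its cores with $\kappa=6$.

**Step 1: the Hilbert space.** For an inner core $Q$ with ball $B$ of radius $r$, put
$$J_Qu=r^{-1}(1-\mathcal P_B)\big((u-P_{Q^+}u)|_{6B}\big).$$
Define
$$Ju=(Du,(J_Ru)_R)\in\mathcal K:=L^2(X)\oplus\bigoplus_RL^2(6B_R).$$
By (H3) and Lemma 3.2, $\|Ju\|\approx\|Du\|$. Set
$$\mathcal K_Q=L^2(Q)\oplus\bigoplus_{R<Q}L^2(6B_R),\qquad\mathcal W_Q=JW_Q.$$
If $R\not<Q$, then $R^+$ contains $Q$ or is disjoint from it, and in both cases $J_R$ vanishes on $W_Q$. So $\mathcal W_Q$ is a closed subspace of $\mathcal K_Q$. Note also that $\mathcal K_QJu$ depends only on the values of $u$ and $Du$ on $Q$.

**Step 2: the spaces $Y_Q$.** Let $\chi$ be a cutoff equal to $1$ on $4B$ and supported in $6B$. Let $\mathcal N$ be the closure in $L^2(6B)$ of the restrictions of functions harmonic in $Q^+$. By (3.1) with $A=1$,
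$$\chi h\in\mathcal V,\qquad\|D(\chi h)\|\lesssim r^{-1}\|h\|_{6B}\qquad(h\in\mathcal N).$$
Let $\mathcal N_0$ be the orthogonal projection of $\mathcal P_B$ onto $\mathcal N$, and put
$$Y_Q=\{E_QJ(\chi h):h\in\mathcal N_0\}.$$

Given $u\in\mathcal V$, let $h=u-P_{Q^+}u$. Its restriction to $6B$ lies in $\mathcal N$, at distance at most $r\|J_Qu\|$ from $\mathcal N_0$. So $E_QJh=E_QJ(\chi h)$ is within $C\|J_Qu\|$ of $Y_Q$.

The children of $Q^+$ are $Q$ and cores disjoint from $Q$. Hence $E_QJP_{Q^+}u=E_QJ\Delta_{Q^+}u$, and
$$\rho_Q(Ju)\lesssim\|J_Qu\|^2+\|D\Delta_{Q^+}u\|^2.$$
Use this for each $R<Q$, together with Lemma 3.2, and use the trivial bound for $R=Q$. We obtain
$$\sum_{R\le Q}\rho_R(Ju)\lesssim\|\mathcal K_QJu\|^2.\tag{4.1}$$

**Step 3: the forms $\gamma_Q$.** By Lax–Milgram there is a unique $\Pi_Qu\in u+W_Q$ with $L\Pi_Qu=0$ in $Q$, and
$$\|D\Pi_Qu\|_Q\lesssim\inf_{w\in W_Q}\|D(u+w)\|_Q\le\|E_QJu\|.$$
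Put $\theta_Qu=r^{-1}P_Q\Pi_Qu$. By (H2), $\|\theta_Qu\|\lesssim\|E_QJu\|$. So $\theta_Q=\Theta_QE_QJ$ for a uniformly bounded operator $\Theta_Q$ on $E_Q$. Define $\gamma_Q(v)=\|\Theta_Qv\|^2$. Then
$$\big|\|\theta_Qu\|-\gamma_Q(\pi_QJu)^{1/2}\big|\lesssim\rho_Q(Ju)^{1/2}.\tag{4.2}$$

**Step 4: testing.** Let $v\in Y_Q$. Since $\mathcal W_Q=JW_Q$, we can write $v=\mathcal K_QJf$ with $f\in\mathcal V$. Put $g=\Pi_Qf$ and
$$b=\mathcal K_QJg=v+J(g-f).$$
Then $\pi_Qb=v$ and $\|b\|\lesssim\|v\|$. For $R\le Q$ we have $\Pi_Rg=g$, so $\theta_Rg=r_R^{-1}P_Rg$. Lemma 3.2 gives
$$\sum_{R\le Q}\|\theta_Rg\|^2\lesssim\|Dg\|_Q^2\lesssim\|v\|^2.$$
Together with (4.1) and (4.2), this proves (2.1) with $\Lambda\lesssim1$.

**Step 5: conclusion.** Lemma 2.1 with $\tau=2$, (4.1) and (4.2) give $\sum_Q\|\theta_Qu\|^2\lesssim\|Du\|^2$. Since $u-\Pi_Qu=P_Qu-r_Q\theta_Qu$,
$$\sum_B\alpha_B(u)\le\sum_Qr_Q^{-2}\|u-\Pi_Qu\|^2\lesssim\|Du\|^2.$$
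By Lemma 3.1 and (1.1), $\|L^{1/2}u\|\lesssim\|Du\|+r_0^{-1}\|u\|$ on $\operatorname{dom}L$, and hence on $\mathcal V$ by density. The same holds for $L^*$. For $u\in\operatorname{dom}L$, the inequality
$$a_0\|Du\|^2\le\|L^{1/2}u\|\,\|(L^*)^{1/2}u\|$$
now gives the reverse estimate. Since $\operatorname{dom}L$ is a core for $L^{1/2}$, the domains coincide. ∎

**Proof of Theorem A.** Take $X=\mathbb R^d$ with the measure $1_\Omega\,dx$, and $r_0=\infty$. Conditions (H0) and (H1) are clear.

In case 1, (H2) is Friedrichs' inequality. In case 2 it follows from Hölder's inequality and the Sobolev inequality for the extension $U$. If $d\le2$, use instead $\|U\|_4\lesssim\|U\|_2^{1-d/4}\|\nabla U\|_2^{d/4}$.

For (H3) let $\mathcal P_B$ be the affine functions, and let $U$ be the extension of $u$ (by zero in case 1). We need Dorronsoro's inequality [Do],
$$\sum_Br_B^{-2}\operatorname{dist}_{L^2(6B,dx)}(U,\mathcal P_B)^2\lesssim\|\nabla U\|^2.\tag{4.3}$$
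To see it, let $U_r$ be the part of $U$ with frequencies at most $1/r$. The balls of radius $r$ contribute at most $C(r^{-2}\|U-U_r\|^2+r^2\|\nabla^2U_r\|^2)$. Sum over the lacunary radii using Plancherel's theorem. ∎

## 5. Metric spaces: proof of Theorem B

Take $r_0=c\operatorname{diam}X$ for a PI space, and a small $r_0>0$ for a manifold. We use the following standard facts. The gradient is a closed operator $H^1(X)\to L^2(X;\mathbb C^n)$ satisfying (H1). At radii below $r_0$ the measure is doubling, (H0) and (H2) hold, and for some $1\le p<2$ and $\sigma\ge1$,
$$\big(\operatorname{avg}_B|u-u_B|^2\big)^{1/2}\lesssim r_B\big(\operatorname{avg}_{\sigma B}|\nabla u|^p\big)^{1/p}.\tag{5.1}$$
For PI spaces see [Ch, KZ, HKST], and for manifolds see [SC].

By Theorem 4.1, it remains to prove the following quantitative form of Cheeger's differentiation theorem. For related work on approximation by harmonic functions, see Hyde [H]. What we need is a bound on the dimension of the approximating spaces.

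**Theorem 5.1.** *The gradient on $H^1(X)$ satisfies (H3).*

*Proof.* Fix a $60$-separated family and form its cores with $\kappa=6$. Take $\mathcal K_Q=L^2(Q;\mathbb C^n)$ and $\mathcal W_Q=\nabla W_Q$. Define
$$\mathcal H_Q=\overline{\{1_Q\nabla h:h\text{ harmonic in }Q\}},\qquad\mathcal H'_Q=\overline{\{1_{5B_Q}\nabla h:h\text{ harmonic in }6B_Q\}}.$$
Then $E_Q\nabla u\in\mathcal H_Q\subset E_Q$. For $R<Q$, restriction gives maps $\mathcal H_Q\to\mathcal H'_R\to\mathcal H_R$.

**Step 1: two estimates.** First, for any collection of disjoint inner cores $R<Q$,
$$\sum_R\|f\|_{5B_R}^2\le C_1^2\|f\|^2\qquad(f\in\mathcal H_Q).\tag{5.2}$$
Indeed, cover $5B_R$ by balls of radius $r_R/4\sigma$, and apply Caccioppoli's inequality and (5.1). This gives
$$\|f\|_{5B_R}^2\lesssim\int_{B_R}\mathcal M(|f|^p)^{2/p},$$
where $\mathcal M$ is the uncentred maximal operator over small balls. The $B_R$ are disjoint and $\mathcal M$ is bounded on $L^{2/p}$, so (5.2) follows.

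Second, the singular values of the restriction $\mathcal H'_R\to\mathcal H_R$ satisfy
$$s_j\le C_2j^{-4}.\tag{5.3}$$
The argument is in the spirit of Colding and Minicozzi [CM]. Write $B_R=B(x,r)$, fix an integer $l$, and let $4r\le s\le5r-r/l$. For small $\eta$, cover $B(x,s+r/2l)$ by at most $C\eta^{-\nu}$ balls of radius $\eta r$ whose $\sigma$-dilates have bounded overlap. Here $\nu$ depends only on the doubling constant. If a harmonic $h$ has the same mean on all these balls, then (5.1) and Caccioppoli's inequality give
$$\|\nabla h\|_{B(x,s)}\le Cl\eta\,\|\nabla h\|_{B(x,s+r/l)}.$$
Iterating $l$ times, the restriction has norm at most $(Cl\eta)^l$ on a subspace of codimension at most $Cl\eta^{-\nu}$. Taking $l\ge4\nu$ gives (5.3).

**Step 2: construction of $Y_Q$.** Let $N=2\ell$ be large and $\epsilon=C_2e^4\ell^{-4}$. We assign to each $Q$ an ordered list of at most $N$ vectors in $\mathcal H_Q$, and let $Y_Q$ be its span. Roots get the empty list. For a child $R$ of $Q$ we do the following.

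1. Restrict the list of $Q$ to $5B_R$ and apply Gram–Schmidt there. This gives $e_1,e_2,\dots$, where dependent vectors are replaced by $0$.
2. Go through $1_Re_1,1_Re_2,\dots$ in order. Keep a vector if its distance from the span of those already kept exceeds $\epsilon$.
3. Append the first $\ell$ left singular vectors of the restriction $\mathcal H'_R\to\mathcal H_R$.

If $\ell$ vectors were kept, they would span a parallelepiped of volume greater than $\epsilon^\ell$. But that volume is at most $s_1\cdots s_\ell\le C_2^\ell(\ell!)^{-4}\le\epsilon^\ell$. So the new list has at most $N$ entries.

For $0\le i\le N$ let $Y_Q^i$ be the span of the first $i$ entries, or of all of them if there are fewer. Put $Y_Q^{N+1}=\mathcal H_Q$. For $f\in Y_Q^i$ with $1\le i\le N$ and a child $R$, either $1_Rf\in Y_R^i$, or one of the first $i$ vectors was discarded. In the second case
$$\operatorname{dist}(1_Rf,Y_R^{i-1})\le\epsilon\sqrt N\,\|f\|_{5B_R}.\tag{5.4}$$
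For $i=N+1$, (5.4) always holds, because of the appended vectors.

**Step 3: harmonic fields stay close to the spaces $Y_R$.** Let $\Gamma_i$ be the least constant such that
$$\sum_{R<Q}\operatorname{dist}(1_Rf,Y_R)^2\le\Gamma_i^2\|f\|^2\qquad\text{for all }Q\text{ and }f\in Y_Q^i.$$
These constants are finite because the forest is finite, and $\Gamma_0=0$. Write $\Gamma=\Gamma_{N+1}$.

Let $f\in Y_Q^i$. If $i\le N$, select the maximal $R<Q$ with $1_Rf\notin Y_R^i$. If $i=N+1$, select the children of $Q$. Only the selected cores and their descendants contribute to the sum.

For selected $R$ write $1_Rf=c_R+z_R$, where $c_R$ is the projection onto $Y_R^{i-1}$. Then $\sum\|c_R\|^2\le\|f\|^2$. By (5.4), applied at the parent of $R$, and by (5.2),
$$\sum\|z_R\|^2\le\delta^2\|f\|^2,\qquad\delta=C_1\epsilon\sqrt N.$$
The triangle inequality gives $\Gamma_i\le\Gamma_{i-1}+\delta(1+\Gamma)$. Summing in $i$ yields $\Gamma\le(N+1)\delta(1+\Gamma)$. Hence $\Gamma\lesssim N^{-5/2}$ for large $N$.

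**Step 4: general gradients.** Apply Lemma 2.1 with
$$\gamma_Q(v)=\sum_{R\in\operatorname{ch}Q}\operatorname{dist}(1_Rv,Y_R)^2\qquad\text{and}\qquad b=v.$$
Since $\gamma_R(\pi_Rv)\le2\gamma_R(1_Rv)+2\rho_R(v)$, Step 3 gives (2.1) with $\Lambda=5\Gamma^2\lesssim N^{-5}$. Take $\tau=640N$. Fix $N$ so large that $\Gamma\le\frac14$ and $(1+N^2\tau\Lambda)^{2N}\le2$. The constant in (2.2) is then at most $\frac1{16}$.

Let $F=\nabla u$ and $\mathsf R^2=\sum_Q\rho_Q(F)$. For a child $R$ of $Q$,
$$E_RF=1_R\big(Z_QF+(E_Q-\pi_Q)F+\pi_QF\big),$$
and the middle term lies in $\mathcal H_Q$. Take distances to $Y_R$ and sum in $\ell^2$. Counting the roots separately, we get
$$\mathsf R\le\|F\|+\|F\|+\Gamma\,\mathsf R+\tfrac14(\|F\|+\mathsf R).$$
Thus $\mathsf R\le5\|\nabla u\|$.

**Step 5: from gradients to functions.** Given a $120\sigma$-separated family, apply the above to the balls $2\sigma B$, so that $Q\supset6\sigma B$. By (5.1), the map $1_Q\nabla h\mapsto(h-h_{6B})|_{6B}$ extends to $\mathcal H_Q$ with norm at most $Cr_B$. Let $\mathcal P_B$ be spanned by the constants and the image of $Y_Q$. Then
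$$\operatorname{dist}_{L^2(6B)}(u,\mathcal P_B)\le\|P_Qu\|+Cr_B\,\rho_Q(\nabla u)^{1/2}.$$
Lemma 3.2 and Step 4 give (H3). ∎

## 6. Parabolic and kinetic operators: proof of Theorem C

In this section $\nabla=\nabla_x$, $\mathcal V=L^2(\mathbb R^{k+1};H_0^1(\Omega))$ and $\mathsf E(u)^2=\|\nabla u\|^2+\||T|^{1/2}u\|^2$. Functions are extended by zero to $G=\mathbb R^{d+k+1}$.

### Hidden coercivity

After Fourier transformation in $(y,t)$, with dual variables $(\eta,\xi)$, the operator $T$ becomes multiplication by $iq$, where $q=\xi-x'\cdot\eta$. We use two ingredients from [N]. The first, from the proof of [N, Lemma 2.2], is
$$|\eta|^{2/3}\|f\|^2\lesssim\|\nabla f\|^2+\||q|^{1/2}f\|^2\qquad(f\in H^1(\mathbb R^d)).\tag{6.1}$$
The second is the multiplier $\mathsf m=iq(q^2+\varepsilon^2|\eta|^{4/3})^{-1/2}$, which satisfies
$$|\mathsf m|\le1,\qquad|\nabla\mathsf m|\le\varepsilon^{-1}|\eta|^{1/3},\qquad iq\,\overline{\mathsf m}\ge|q|-\varepsilon|\eta|^{2/3}.\tag{6.2}$$

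Since $\mathsf m$ is bounded and Lipschitz in $x$, it preserves $H^1_0(\Omega)$. So the computation of [N, Lemma 3.1] applies on $\mathbb V$: for small $\varepsilon$ and then small $c$, the multiplier $S=1+c\,\mathsf m$ is an isomorphism of $\mathbb V$ with
$$\mathsf E(Su)\lesssim\mathsf E(u),\qquad\operatorname{Re}\langle Hu,Su\rangle\gtrsim\mathsf E(u)^2,\qquad\operatorname{Re}\langle u,Su\rangle=\|u\|^2.$$
The multiplier $1-c\,\mathsf m$ does the same for the adjoint form.

The Lax–Milgram and duality arguments of [N, Propositions 3.2 and 4.2] use only these properties. They show that $H$ is maximal accretive, that $H^*$ is given by the adjoint form, and that Theorem C follows from
$$\mathcal S_H(u)+\mathcal S_{H^*}(u)\lesssim\mathsf E(u)\qquad(u\in\mathbb V).$$
We treat $H$. The sign of $T$ plays no role.

**Lemma 6.1.** *Let $w\in\mathcal V$ have bounded support, and let $Tw=f+\operatorname{div}F$ in $\mathcal O$ with $f,F\in L^2$. Then $\operatorname{Re}\langle f,w\rangle=\operatorname{Re}\langle F,\nabla w\rangle$ and*
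$$\mathsf E(w)^2\lesssim\|\nabla w\|^2+\|F\|^2+\|f\|\|w\|.$$

*Proof.* For almost every $(\eta,\xi)$ we have $iq\hat w=\hat f+\operatorname{div}\hat F$ in $H^{-1}(\Omega)$. Testing with $\hat w$ gives the identity. Testing with $\mathsf m\hat w$ and using (6.2) gives
$$\||q|^{1/2}\hat w\|^2\le\varepsilon|\eta|^{2/3}\|\hat w\|^2+\|\hat f\|\|\hat w\|+\|\hat F\|\big(\|\nabla\hat w\|+\varepsilon^{-1}|\eta|^{1/3}\|\hat w\|\big).$$
All terms are finite. Use (6.1), absorb, and integrate in $(\eta,\xi)$. ∎

### Geometry

The group law $(x_0,y_0,t_0)\circ(x,y,t)=(x_0+x,\,y_0+y-tx_0',\,t_0+t)$ makes $\nabla$ and $T$ left invariant. Fix a left-invariant metric on $G$ that is homogeneous for the dilations $(sx,s^3y,s^2t)$ [HS]. Then $D=\nabla$ on $\mathcal V$ satisfies (H0)–(H2) with $r_0=\infty$.

Define $\alpha_B$ using distributional solutions $h\in\mathcal V$ of $Hh=f$ in $2B\cap\mathcal O$. Lemma 3.1 remains true. Indeed, take $\chi$ smooth with $|T\chi|\lesssim r^{-2}$. The identity in Lemma 6.1, applied to $\chi g$, justifies testing with $\chi^2g$. The only new term is $\lambda^2\int\chi\,T\chi\,|g|^2=O(\epsilon^2\|g\|_{2B}^2)$.

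Balls are comparable to the product boxes
$$U(z_0,s)=\{|x-x_0|<s\}\times\{|t-t_0|<s^2,\ |y-y_0+(t-t_0)x_0'|<s^3\}.$$
For a box $U$ of size $s$, let $\beta_U(u)$ be $s^{-2}$ times the squared $L^2(U)$ distance from $u$ to the affine functions of $x$.

**Lemma 6.2.** *For boxes with lacunary sizes and bounded overlap at each size, $\sum_U\beta_U(u)\lesssim\mathsf E(u)^2$ for all $u\in L^2(G)$.*

*Proof.* The projection onto affine functions of $x$ is the product of two commuting projections: affine approximation on each slice, and averaging in $(y,t)$. The errors of the first are controlled by (4.3) on each slice.

For the second, two points of $U$ with the same $x$ have the form $(x,y,t)$ and $(x,y-ax'+b,t+a)$, with $|a|\le2s^2$ and $|b|\le4s^3$. By Plancherel's theorem, the boxes of size $s$ contribute at most
$$Cs^{-2}\int\min(1,s^2|q|+s^3|\eta|)^2\,|\hat u|^2.$$
The sum over $s$ is at most $C\int(|q|+|\eta|^{2/3})|\hat u|^2$. Now apply (6.1). ∎

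### Application of Lemma 2.1

Take $\kappa$ large. Fix a $10\kappa$-separated subfamily of $\mathcal B$, and put $\mathcal K_Q=L^2(Q\cap\mathcal O;\mathbb C^d)$ and $\mathcal W_Q=\nabla W_Q$.

**The spaces $Y_Q$.** For $B=B(z,r)$ choose a fixed multiple $s$ of $r$ such that
$$Q\subset U(z,s/2),\qquad U_Q:=U(z,s)=I\times I'\subset Q^+.$$
Let $\chi\in C_c^\infty(I)$ be a cutoff equal to $1$ on $\frac12I$. Let $\mathcal N$ be the closure in $L^2(I)$ of the functions in $H^1_0(\Omega)$ that are harmonic in $I\cap\Omega$. Let $\mathcal N_0$ be the projection of the affine functions onto $\mathcal N$. For $h\in\mathcal N_0$ put $\tilde h=\chi(x)h(x)1_{I'}(y,t)\in\mathcal V$, and let
$$Y_Q=\{1_Q\nabla\tilde h:h\in\mathcal N_0\}\subset E_Q.$$
This space has dimension at most $d+1$.

For $u\in\mathcal V$, almost every slice of $u-P_{Q^+}u$ over $I'$ lies in $\mathcal N$. Argue as in Step 2 of Theorem 4.1, with Caccioppoli's inequality on each slice. This gives $h\in\mathcal N_0$ with
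$$r^{-2}\|u-\tilde h\|_Q^2+\|E_Q\nabla u-1_Q\nabla\tilde h\|^2\lesssim e_Q(u),\tag{6.3}$$
where
$$e_Q(u)=\beta_{U_Q}(u)+r^{-2}\|P_{Q^+}u\|^2+\|\nabla\Delta_{Q^+}u\|^2.$$

**Test functions.** Let $v=1_Q\nabla\tilde h\in Y_Q$ and $\delta(z)=\operatorname{dist}(z,G\setminus Q)\lesssim r$. On $C_c^\infty(Q\cap\mathcal O)$ the form
$$(w,\varphi)\mapsto-\langle w,T\varphi\rangle+\langle A\nabla w,\nabla\varphi\rangle+\langle\delta^{-2}w,\varphi\rangle$$
is coercive for the norm $\|\nabla\varphi\|+\|\varphi/\delta\|$. For fixed $\varphi$ it is continuous in $w$ in that norm. Lions' representation lemma, applied to the functional $-\langle Av,\nabla\varphi\rangle$, gives a solution $w$ in the completion, which is contained in $W_Q$.

Since $T\tilde h=0$ in $Q$, the function $g=\tilde h+w$ satisfies
$$Hg=-\delta^{-2}w\ \text{ in }Q\cap\mathcal O,\qquad\|\nabla w\|+\|w/\delta\|\lesssim\|v\|.\tag{6.4}$$
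For $R\le Q$ we have $\delta\ge r_R$ on $2B_R$. Summing a geometric series at each point gives
$$\sum_{R\le Q}\alpha_{B_R}(g)\le\sum_{R\le Q}r_R^2\|\delta^{-2}w\|_{2B_R}^2\lesssim\|v\|^2.\tag{6.5}$$

As $\alpha_B(w)\le r^{-2}\|w\|^2$, we also get $\alpha_B(\tilde h)\lesssim\|v\|^2$. So $\gamma_Q(v):=\alpha_B(\tilde h)$ is a well-defined, uniformly bounded quadratic form on $Y_Q$. By (6.3), for all $u\in\mathcal V$,
$$\rho_Q(\nabla u)+\big|\alpha_B(u)^{1/2}-\gamma_Q(\pi_Q\nabla u)^{1/2}\big|^2\lesssim e_Q(u).\tag{6.6}$$

**Testing.** We claim that
$$\sum_{R<Q}\beta_{U_R}(g)\lesssim\|v\|^2.\tag{6.7}$$
Take a Whitney cover of $Q$ by boxes $U(z_i,s_i)$. Choose it so that the boxes $U_i=U(z_i,3s_i)$ lie in $Q$, have bounded overlap, and satisfy $\delta\approx s_i$ on $U_i$. For $R<Q$ we have $\delta\ge\kappa r_R$ at the centre of $B_R$. So, for $\kappa$ large, $U_R$ lies in some $U(z_i,2s_i)$.

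Let $\chi_i\in C_c^\infty(U_i)$ be a scaled cutoff equal to $1$ on $U(z_i,2s_i)$, and let $c_i$ be the mean of $\tilde h$ on $U_i$. By Lemma 6.2, the left side of (6.7) is at most
$$C\sum_i\Big(\mathsf E\big(\chi_i(\tilde h-c_i)\big)^2+\mathsf E(\chi_iw)^2\Big).$$
On $U_i$ the function $\tilde h$ depends only on $x$. Poincaré's inequality and $\||T|^{1/2}f\|^2\le\|f\|\|Tf\|$ therefore bound the first term by $C\|v\|_{U_i}^2$. For the second term, (6.4) gives
$$T(\chi_iw)=\operatorname{div}(\chi_iA\nabla g)-\nabla\chi_i\cdot A\nabla g+(T\chi_i-\chi_i\delta^{-2})w\quad\text{in }\mathcal O.$$
By Lemma 6.1,
$$\mathsf E(\chi_iw)^2\lesssim\|v\|_{U_i}^2+\|\nabla w\|_{U_i}^2+\|w/\delta\|_{U_i}^2.$$
Summing over $i$ proves (6.7).

By (6.7) and Lemma 3.2, $\sum_{R<Q}e_R(g)\lesssim\|v\|^2$. Put $b=1_Q\nabla g=v+\nabla w$. Then $\pi_Qb=v$ and $\rho_Q(b)=0$. The terms of (2.1) with $R<Q$ are controlled by (6.5) and (6.6). So (2.1) holds with $\Lambda\lesssim1$.

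Lemma 2.1, (6.6), and Lemmas 3.2 and 6.2 now give
$$\sum_B\alpha_B(u)\lesssim\|\nabla u\|^2+\sum_Qe_Q(u)\lesssim\mathsf E(u)^2.$$
By Lemma 3.1, $\mathcal S_H(u)\lesssim\mathsf E(u)$. This proves Theorem C. ∎

## 7. The Neumann counterexample: proof of Theorem D

We realise McIntosh's abstract counterexample on a graph and then on a domain. The graph discretises an Ornstein–Uhlenbeck operator. The link between such operators and the abstract square root problem appears in Maas and van Neerven [MN].

Every operator $L$ below comes from a closed form $\mathfrak a$ with a symmetric energy $\mathcal E$, where $|\mathfrak a(u,u)-\mathcal E(u)|\le\varepsilon\mathcal E(u)$. Call $L$ *$K$-bad* if $\mathcal S_L(u)>K\mathcal E(u)^{1/2}$ for some $u$.

**Transfer principle.** Let $L$ and a sequence $L_\nu$ be such operators. Let $\iota_\nu$ be linear maps between the underlying Hilbert spaces that preserve the form domains. Suppose that $\|\iota_\nu u\|\to\|u\|$ and $\mathcal E_\nu(\iota_\nu u)\to\mathcal E(u)$. Suppose also that for each $u\in\operatorname{dom}L$, uniformly in $\varphi$,
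$$|\mathfrak a_\nu(\iota_\nu u,\varphi)-\langle\iota_\nu Lu,\varphi\rangle|\le o(1)\big(\|\varphi\|+\mathcal E_\nu(\varphi)^{1/2}\big).\tag{7.1}$$
Apply (7.1) to $\mathcal R_\lambda u$, with $\varphi=(1+\lambda^2L_\nu)^{-1}\iota_\nu u-\iota_\nu\mathcal R_\lambda u$. Coercivity shows that $\|\varphi\|\to0$. By Fatou's lemma,
$$\liminf_\nu\mathcal S_{L_\nu}(\iota_\nu u)\ge\mathcal S_L(u).$$
In particular, if $L$ is $K$-bad, then so is $L_\nu$ for large $\nu$.

**Step 1: matrices** (after [Mc]). We claim that for every $K$ there is a $K$-bad matrix
$$M=\Sigma\operatorname{diag}(b_1,\dots,b_n)\Sigma,\qquad\mathcal E(\zeta)=|\Sigma\zeta|^2,$$
with $\Sigma$ real and positive definite and $|b_j-1|\le\varepsilon$.

Suppose not. By (1.1) and an orthogonal change of basis, the matrices $(\Sigma(1+z\mathsf B)\Sigma)^{1/2}\Sigma^{-1}$ are uniformly bounded for $|z|\le\varepsilon$ and all real symmetric contractions $\mathsf B$. Take $\Sigma=\operatorname{diag}(\sigma^j)$. The derivative at $z=0$ has entries
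$$\frac{\sigma^j}{\sigma^j+\sigma^k}\,\mathsf B_{jk},$$
and it is uniformly bounded by Cauchy's estimate. Letting $\sigma\to\infty$, triangular truncation would be uniformly bounded on real symmetric matrices.

This is false. Take the $n\times n$ block matrix with zero diagonal blocks and off-diagonal blocks $\frac1{j-k}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Its norm is at most $\pi$, while its triangular part has norm at least $c\log n$.

**Step 2: finite graphs.** Let $\phi$ be the probability density on $\mathbb R^n$ proportional to $e^{-|\Sigma x|^2/2}$. Consider the grid $h\mathbb Z^n\cap[-1/h,1/h]^n$, with vertex masses $m_x=h^n\phi(x)$. Give the edge $e=\{x,x+he_j\}$ the conductance $c_e=h^{n-2}\phi(x+he_j/2)$ and the coefficient $b_e=b_j$. The form is
$$\sum_{e=\{x,y\}}b_ec_e\,(f(x)-f(y))\,\overline{(g(x)-g(y))},$$
and the energy is obtained by setting $b_e=1$.

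Put $\iota\zeta(x)=\zeta\cdot\Sigma x$. As $h\to0$, its norm tends to $|\zeta|$ and its energy to $|\Sigma\zeta|^2$. At interior vertices the graph operator maps $\iota\zeta$ to
$$\sum_jb_j(\Sigma\zeta)_j\frac{\phi(x-he_j/2)-\phi(x+he_j/2)}{h\,\phi(x)}=\iota M\zeta(x)+O(he^{C|x|}).$$
At boundary vertices the error is $O(h^{-1}e^{C|x|})$, which is negligible by Gaussian decay. So (7.1) holds, and we obtain a $K$-bad finite connected graph.

**Step 3: rooms and corridors.** Since $d\ge3$, we can place the vertices in $\mathbb R^d$ so that the straight edges meet only at common endpoints. Surround each vertex $x$ by a convex polytope $\Omega_x$, such that each incident edge leaves it perpendicularly through the interior of a face. Scale the polytopes so that $|\Omega_x|=\omega m_x$. Fix $\omega$ so small that their closures are disjoint and miss all non-incident edges.

Join the faces by straight circular cylinders around the edges. If the cylinder for $e$ has length $l_e$, give it cross-sectional area $\theta\omega c_el_e$. For small $\theta$ the cylinders are disjoint. Let the domain be the union of the rooms, the cylinders and their end discs. Put $a=b_e$ on the cylinder for $e$, and $a=1$ on the rooms. On $H^1$ use the squared norm $\omega^{-1}\int|u|^2$ and the form $(\omega\theta)^{-1}\int a\nabla u\cdot\nabla\bar\varphi$.

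Let $\iota f$ equal $f(x)$ on $\Omega_x$ and be linear along the cylinders. This map preserves the energy exactly, and preserves the norm in the limit $\theta\to0$. Moreover,
$$\mathfrak a_\theta(\iota f,\varphi)=\sum_{e=\{x,y\}}b_ec_e\,(f(x)-f(y))\,\overline{(\varphi_{e,x}-\varphi_{e,y})},$$
where $\varphi_{e,x}$ is the mean of $\varphi$ over the end disc of the cylinder on $\partial\Omega_x$. The trace embedding $H^1(\Omega_x)\to L^p(\partial\Omega_x)$ holds for some $p>2$. With Poincaré's and Hölder's inequalities it gives
$$|\varphi_{e,x}-\varphi_{\Omega_x}|\le C\theta^{-1/p}\|\nabla\varphi\|_{\Omega_x}\le C\theta^{1/2-1/p}\,\mathcal E_\theta(\varphi)^{1/2}.$$
If each $\varphi_{e,x}$ is replaced by the room mean $\varphi_{\Omega_x}$, the sum becomes
$$\sum_xm_xLf(x)\,\overline{\varphi_{\Omega_x}}=\langle\iota Lf,\varphi\rangle+O(\theta^{1/2})\|\varphi\|.$$
So (7.1) holds again.

Being $K$-bad is unaffected by multiplying the norm or the form by a constant, and by dilating the domain. After shrinking, we obtain connected domains $\Omega^{(j)}$ of diameter at most $2^{-j}$, Neumann operators $L_j$ on them, and functions $u_j$ with
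$$\mathcal S_{L_j}(u_j)>j\,\|u_j\|_{H^1}.$$

**Step 4: a single domain.** Place the $\Omega^{(j)}$ at positive distances from each other in a bounded part of $\{x_d>0\}$, so that each closure touches $\{x_d=0\}$ at a point $z_j$. Let $\Omega^{(0)}$ be an open box in $\{x_d<0\}$ whose top face contains all the $z_j$. For small $\delta_j$ put
$$\Omega=\Omega^{(0)}\cup\bigcup_{j\ge1}\big(\Omega^{(j)}\cup B(z_j,\delta_j)\big).$$
This set is bounded, open and connected. Extend the coefficient by $1$, and let $L$ be the Neumann operator on $\Omega$.

Let $\chi$ be a cutoff that vanishes on $B(z_j,2\delta_j)$ and equals $1$ outside $B(z_j,3\delta_j)$. For $u\in H^1(\Omega^{(j)})$, the zero extension $\iota u$ of $\chi u$ lies in $H^1(\Omega)$. The domain $\Omega^{(j)}$ consists of finitely many convex pieces, so $u\in L^{2d/(d-2)}$. Since $\|\nabla\chi\|_{L^d}$ is bounded, Hölder's inequality shows that $\chi u\to u$ in $H^1(\Omega^{(j)})$ as $\delta_j\to0$.

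Hence the hypotheses of the transfer principle hold, uniformly with respect to the rest of $\Omega$. Choose each $\delta_j$ so small that $\mathcal S_L(\iota u_j)>j\,\|\iota u_j\|_{H^1(\Omega)}$. If $H^1(\Omega)\subset\operatorname{dom}L^{1/2}$, the closed graph theorem and (1.1) would give $\mathcal S_L(u)\lesssim\|u\|_{H^1(\Omega)}$. This is a contradiction. ∎
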